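\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}

\newcommand\R{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\parindent=0pt
\title{Interaction along null hyperplanes for defocusing waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interaction Morawetz inequality for defocusing wave equations in dimension $d\ge 4$, without symmetry. It implies that the Strichartz estimate $\||\nabla|^{(5-d)/4}u\|_{L^4_{t,x}}\le C E^{1/2}$, where $E$ is the energy, holds for large nonlinear waves, with a constant that does not depend on the nonlinearity. For the energy critical equation, we deduce that the scattering norm is bounded by a power of the energy; the bounds previously available for non radial data were at least exponential. We also obtain global regularity and scattering for a logarithmically supercritical equation in dimension $4$, for large non radial data.
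\end{abstract}
\subjclass[2020]{35L71, 35B45, 35B40}
\keywords{nonlinear wave equation, interaction Morawetz inequality, null hyperplanes, scattering, supercritical equation}
\maketitle
\tableofcontents

\section{Introduction and statement of the results}
\subsection{General results about defocusing waves}

The subject of this paper is the semilinear wave equation in dimension $d\ge4$,
\begin{equation}\label{eq:nlw}
\begin{cases}
\partial_{tt}u-\Delta u+f(u)=0,\\
(u,\partial_tu)_{|t=0}=(u_0,u_1),
\end{cases}
\quad (t,x)\in I\times\R^d,
\end{equation}
where $I$ is an interval and $f:\R\to\R$ is continuous and defocusing, in the sense that
\begin{equation}\label{hyp}
zf(z)\ge 2F(z)\ge0\quad\text{for all }z\in\R,\qquad\text{where }F(z)=\int_0^zf.
\end{equation}
This allows $f(z)=\mu z+|z|^{p-1}z$ for all $\mu\ge0$ and all $p>1$, supercritical powers included. The conserved energy is
\[ E=\int_{\R^d}\Big(\frac12|\partial_tu|^2+\frac12|\nabla u|^2+F(u)\Big)dx. \]

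The energy of a free wave ends up close to the light cone. C\^ote and Laurent \cite{CL24} describe it there by means of the Radon transform, and so extend to general data the radial formulas of \cite{CKS14}. The same description applies to a nonlinear wave once the nonlinearity has ceased to act. We ask how much nonlinear interaction can take place before that, in terms of $E$ alone.

For radial data, the answer comes from the inequality of Morawetz \cite{Mor68}, whose weight is centered at the origin. Without symmetry, the solution may concentrate many times, at unrelated places and scales, and no fixed center sees all of this. For the Schr\"odinger equation, the remedy is the interaction Morawetz inequality of \cite{CKSTT04}, in which the center is averaged against the mass density of the solution. We show that waves satisfy an inequality of this kind, provided that time slices are replaced with null hyperplanes.

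\bigskip

Let us fix some notation.

\begin{definition}
A solution of \eqref{eq:nlw} is \emph{regular} if it belongs to $\mathcal C(I,H^2)\cap\mathcal C^1(I,H^1)\cap\mathcal C^2(I,L^2)$ and has compact support in $J\times\R^d$ for every compact interval $J\subset I$.
\end{definition}

Given $\omega\in\mathbb S^{d-1}$, we parametrize the null hyperplane $\{t-x\cdot\omega=s\}$ by $t$ and by $y\in\omega^\perp\simeq\R^{d-1}$, and we let
\begin{equation}\label{def:psi}
\psi(s,t,y)=u\big(t,(t-s)\omega+y\big).
\end{equation}
For fixed $(s,y)$, the point $(t,(t-s)\omega+y)$ runs along a light ray. Integration along these rays gives three nonnegative functions of $(s,y)$:
\begin{equation}\label{def:dens}
m=\int_I\psi^2\,dt,\qquad \rho=\int_I(\partial_t\psi)^2\,dt,\qquad G=\int_I\Big(\frac12\psi f(\psi)-F(\psi)\Big)dt.
\end{equation}
We write $|\nabla|$ for the multiplier $|\xi|$ in the space variables, and $A\lesssim B$ when $A\le CB$ for a constant $C$ that depends only on $d$.

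\begin{thm}[Interaction Morawetz and Strichartz estimates]\label{th1}
Let $d\ge4$, let $f$ satisfy \eqref{hyp}, and let $u$ be a regular solution of \eqref{eq:nlw} with energy $E$.

1) (Null hyperplanes) For every $\omega\in\mathbb S^{d-1}$,
\begin{align}
\int_\R\iint\frac{G(s,y)\rho(s,y')}{|y-y'|}\,dy\,dy'\,ds&\lesssim E^2,\label{im:G}\\
\int_\R\int m(s,y)\rho(s,y)\,dy\,ds&\lesssim E^2\qquad\text{if }d=4,\label{im:4}\\
\int_\R\iint\frac{m(s,y)\rho(s,y')}{|y-y'|^3}\,dy\,dy'\,ds&\lesssim E^2\qquad\text{if }d\ge5.\label{im:5}
\end{align}

2) (Space-time bound) One has
\begin{equation}\label{est:Z}
\big\||\nabla|^{\frac{5-d}4}u\big\|_{L^4(I\times\R^d)}\lesssim E^{1/2}.
\end{equation}
\end{thm}

For $f=0$, \eqref{est:Z} is one of the Strichartz estimates. The theorem says that it survives any defocusing nonlinearity, for data of any size, with a constant independent of $f$ and $I$. As far as we know, no such estimate was available for large non radial data. Interpolation with the energy gives bounds in Lebesgue spaces.

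\begin{cor}\label{cor:leb}
Under the assumptions of Theorem \ref{th1},
\[ \|u\|_{L^a(I,L^b(\R^d))}\lesssim E^{1/2}\qquad\text{if}\quad \max(4,d-1)\le a\le\infty,\quad \frac1a+\frac db=\frac{d-2}2, \]
where the constant may also depend on $a$. In particular, this holds for $L^4_tL^{16/3}_x$ and $L^5_{t,x}$ if $d=4$, and for $L^4_{t,x}$ if $d=5$.
\end{cor}

\subsection{The energy critical equation}

We now take $f(z)=|z|^{\frac4{d-2}}z$, and we denote
\[ q=\frac{2(d+1)}{d-2}. \]
By the works of Struwe \cite{Str88}, Grillakis \cite{Gri90}, Shatah and Struwe \cite{SS94}, Bahouri and Shatah \cite{BS98}, Bahouri and G\'erard \cite{BG99} and Nakanishi \cite{Nak99}, finite energy solutions are global and scatter, and their $L^q_{t,x}$ norm is bounded by a function of the energy. For radial data this function can be taken polynomial, thanks to the Morawetz inequality and the radial Sobolev embedding (see \cite{GSV92,Tao06}).

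For general data, the explicit bounds come from an induction on the energy \cite{Nak99} or from a pigeonhole argument on scales. The second method led Tao \cite{Tao06} to the bound $C(1+E)^{CE^{105/2}}$ in dimension $3$. To our knowledge, no bound better than exponential was known in any dimension. This is our second main result.

\begin{thm}[Polynomial bounds]\label{th2}
Let $d\ge4$, $f(z)=|z|^{\frac4{d-2}}z$ and $(u_0,u_1)\in\dot H^1\times L^2(\R^d)$. The solution $u$ of \eqref{eq:nlw} is global and
\begin{equation}\label{est:S}
\int_\R\int_{\R^d}|u|^q\,dx\,dt\lesssim
\begin{cases}
E^{q/2}&\text{if }d=4,5,\\
E^{q/2}+E^{d-3}&\text{if }d\ge6.
\end{cases}
\end{equation}
Moreover, there is $\eta_0=\eta_0(d)>0$ with the following property. For $0<\eta\le\eta_0$, the real line is a union of at most $1+\eta^{-q}\|u\|_{L^q}^q$ intervals $J$, on each of which there is a free wave $v_J$ such that
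\begin{equation}\label{est:free}
\sup_{t\in J}\|\nabla_{t,x}(u-v_J)(t)\|_{L^2}\lesssim\eta^{\frac4{d-2}}E^{1/2}.
\end{equation}
\end{thm}

Thus a solution is close to a chain of polynomially many free waves. It scatters, so that \cite[Theorem 1.1]{CL24} describes it as $t\to\pm\infty$. The proof does not use the earlier global results.

\begin{remark}
The true growth is indeed a power of $E$. Take $(u_0,u_1)=(A\chi,0)$, where $\chi\in\mathcal C^\infty_c$ equals $1$ on $\{|x|\le2\}$ and $A$ is large. On $\{|t|\le1,\ |x|\le1\}$, $u$ is a periodic solution of $u''+f(u)=0$ with amplitude $A$ and small period. Hence $\iint|u|^q$ is at least of order $A^q$, that is, of order $E^{\frac{d+1}d}$. We do not know the optimal exponent.
\end{remark}

\subsection{A supercritical equation}

Since the constant in \eqref{est:Z} does not depend on $f$, the estimate remains useful slightly above the critical power.

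\begin{thm}\label{th3}
Let $d=4$, $f(z)=z^3\sqrt{\log(2+z^2)}$ and $u_0,u_1\in\mathcal C_c^\infty(\R^4)$. The solution of \eqref{eq:nlw} is global and smooth, and it scatters in $\dot H^1\times L^2$. For an absolute constant $C$,
\begin{equation}\label{est:H3}
\sup_{t\in\R}\|\nabla_{t,x}u(t)\|_{H^2}\le\big(2+\|\nabla_{t,x}u(0)\|_{H^2}\big)^{Ce^{CE^2}}.
\end{equation}
\end{thm}

In dimension $3$, Tao \cite{Tao07} treated $z^5\log(2+z^2)$ for radial data. Without symmetry, Roy \cite{Roy09} reached a small power of $\log\log$, and Colombo and Haffter \cite{CH23} a supercritical power that depends on the size of the data. Theorem \ref{th3} seems to be the first result that allows a power of the logarithm for large non radial data.

\subsection{Outline and organisation of the paper}

In the variables \eqref{def:psi}, the wave equation is of first order in $s$, and it resembles a Schr\"odinger equation in $y$ with $s$ as its time. This Galilean structure is well known in physics \cite{Dir49,Sus68}, and norms adapted to null hyperplanes were used by Tataru \cite{Tat01} for wave maps. We combine this structure with the functional of \cite{CKSTT04}; see also \cite{PV09} and \cite{Ser18} for related positivity arguments.

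Two facts make the combination work. First, the conserved density $\rho$ is an exact square, with no contribution from the Lagrangian, so that the leading terms form a sum of squares. Second, the Lagrangian in the momentum flux is expressed through the wave operator applied to $u^2$. After integration along light rays, only the transverse Laplacian of $m$ remains, up to boundary terms. We are then left with the bilaplacian of $|y|$ in $\R^{d-1}$, which has the right sign when $d\ge4$.

The sign is lost for $d=3$, and another weight does not restore it, because nonnegative superharmonic functions on $\R^2$ are constant. The existence of polynomial bounds in dimension $3$ is not settled here.

\bigskip

Section \ref{sec:2} contains the proofs of Theorem \ref{th1} and Corollary \ref{cor:leb}. Theorem \ref{th2} is proved in section \ref{sec:3}, and Theorem \ref{th3} in section \ref{sec:4}. Two elementary computations are gathered in Appendix \ref{app}.

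\section{Proof of Theorem \ref{th1} and consequences}\label{sec:2}

By exhaustion and translation in time, we may assume that $I=[0,T]$. We extend $u$ to $\R\times\R^d$ by solving the free wave equation for $t\le0$ and for $t\ge T$, with the Cauchy data of $u$ at $t=0$ and $t=T$. The extension is still denoted by $u$.

We take $\omega=e_1$ and write $x=(x_1,y)$, with $y\in\R^n$ and $n=d-1\ge3$. Then $\psi(s,t,y)=u(t,t-s,y)$. Until the end of subsection \ref{ss:func}, $\nabla$, $\dv$ and $\Delta$ act on $y$ only, and subscripts denote derivatives of $\psi$.

\subsection{Conservation laws along light rays}

Fix $T'>T$. The interval $[-T',T']$ is the union of
\[ I_1=[-T',0],\qquad I_2=[0,T],\qquad I_3=[T,T']. \]
We agree that $f$ and $F$ stand for $0$ on $I_1$ and $I_3$. Since $\partial_tu=\psi_t+\psi_s$ and $\partial_{x_1}u=-\psi_s$, on each of the three intervals we have
\begin{equation}\label{eq:psi}
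\psi_{tt}+2\psi_{ts}-\Delta\psi+f(\psi)=0.
\end{equation}
Let
\begin{align*}
e&=\tfrac12(\psi_t+\psi_s)^2+\tfrac12\psi_s^2+\tfrac12|\nabla\psi|^2+F(\psi),\\
h&=\tfrac12\psi_t^2+\tfrac12|\nabla\psi|^2+F(\psi),\\
\Lambda&=-\tfrac12\psi_t^2-\psi_t\psi_s+\tfrac12|\nabla\psi|^2+F(\psi).
\end{align*}
Here $e$ is the energy density, and $0\le h\le2e$.

\begin{lem}\label{lem:local}
On each of the three intervals, and for $1\le k\le n$,
\begin{gather}
\partial_te+\partial_sh-\dv\big((\psi_t+\psi_s)\nabla\psi\big)=0,\label{id:e}\\
\partial_s(\psi_t^2)+\partial_th-\dv(\psi_t\nabla\psi)=0,\label{id:m}\\
\partial_s(\psi_t\psi_k)+\partial_t\big((\psi_t+\psi_s)\psi_k\big)-\dv(\psi_k\nabla\psi)+\partial_k\Lambda=0,\label{id:p}\\
-\Lambda=\tfrac12\psi f(\psi)-F(\psi)-\tfrac14\Delta(\psi^2)+\tfrac12\partial_t\big(\psi(\psi_t+2\psi_s)\big).\label{id:L}
\end{gather}
\end{lem}

\begin{proof}
Multiply \eqref{eq:psi} by $\psi_t+\psi_s$, $\psi_t$, $\psi_k$ and $\psi$ respectively. For \eqref{id:e} and \eqref{id:p}, use
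\begin{align*}
\psi_{tt}\psi_s&=\partial_t(\psi_t\psi_s)-\tfrac12\partial_s(\psi_t^2),\\
2\psi_{ts}\psi_k&=\partial_s(\psi_t\psi_k)+\partial_t(\psi_s\psi_k)-\partial_k(\psi_t\psi_s).
\end{align*}
These computations are legitimate for a regular solution. Indeed, on each interval $\psi$ is $H^2$ in all its variables and has compact support, so that products of two first derivatives are in $W^{1,1}$. The equation gives $f(\psi)\in L^2$. Since $0\le2F(\psi)\le\psi f(\psi)$, a truncation of $\psi$ shows that $F(\psi)\in W^{1,1}$ and that the chain rule holds.
\end{proof}

At fixed $t$, we have $ds\,dy=dx$. By \eqref{id:e}, $\iint e\,ds\,dy$ is constant on each interval. It equals $E$ on $I_2$, and it is at most $E$ on $I_1$ and $I_3$ because $F\ge0$. Integrating \eqref{id:e} over $\{s\le s_0\}$, we then get the flux bound
\begin{equation}\label{flux}
\int_{-T'}^{T'}\int_{\R^n}h(s_0,t,y)\,dy\,dt\le3E\qquad\text{for all }s_0\in\R.
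\end{equation}

From now on, $m$, $\rho$ and $G$ are defined as in \eqref{def:dens}, but with integrals over $[-T',T']$. This leaves $G$ unchanged and can only increase $m$ and $\rho$. We also let
\[ j=-\int_{-T'}^{T'}\psi_t\nabla\psi\,dt,\qquad B=\int_{-T'}^{T'}\nabla\psi\otimes\nabla\psi\,dt. \]
For a density $g$, we denote $[g]=\sum_{i=1}^3\int_{I_i}\partial_tg\,dt$. This is a signed sum of the six values of $g$ at the endpoints of the three intervals.

\begin{lem}\label{lem:fluid}
One has
\begin{align}
\partial_s\rho+\dv j&=r_0,\label{fl:1}\\
\partial_sj+\dv B+\nabla\Big(G-\frac14\Delta m+r_2\Big)&=r_1,\label{fl:2}
\end{align}
where
\[ r_0=-[h],\qquad r_1=[(\psi_t+\psi_s)\nabla\psi],\qquad r_2=\tfrac12[\psi(\psi_t+2\psi_s)]. \]
Furthermore,
\begin{gather}
\sup_s\int(\rho+|j|)\,dy\lesssim E,\qquad\iint(|r_0|+|r_1|)\,dy\,ds\lesssim E,\label{bd:1}\\
\int_\R\sup_{y'}\int\frac{|r_2(s,y)|}{|y-y'|}\,dy\,ds\lesssim E.\label{bd:2}
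\end{gather}
\end{lem}

\begin{proof}
Integrating \eqref{id:m} in $t$ gives \eqref{fl:1}. Integrating \eqref{id:p} and \eqref{id:L} gives
\[ \partial_sj+\dv B-\nabla\int\Lambda\,dt=r_1,\qquad-\int\Lambda\,dt=G-\frac14\Delta m+r_2, \]
which is \eqref{fl:2}.

The first bound in \eqref{bd:1} follows from \eqref{flux}. The second one holds because $h$ and $|(\psi_t+\psi_s)\nabla\psi|$ are at most $2e$. Finally, as $n\ge3$, Hardy's inequality in $\R^n$ gives, for fixed $t$, $s$ and $y'$,
\[ \int\frac{|\psi(\psi_t+2\psi_s)|}{|y-y'|}\,dy\lesssim\|\nabla\psi\|_{L^2_y}\|\psi_t+2\psi_s\|_{L^2_y}\lesssim\int e\,dy. \]
We apply this at the six endpoints and integrate in $s$ to get \eqref{bd:2}.
\end{proof}

\subsection{The interaction functional}\label{ss:func}

For $\e>0$, let $w(y)=(\e^2+|y|^2)^{1/2}$. Its derivatives of positive order are bounded, and by Appendix \ref{app},
\begin{gather}
|\nabla w|\le1,\qquad\nabla^2w\ge0,\qquad\frac{n-1}w\le\Delta w\le\frac n{|y|},\label{w:1}\\
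-\Delta^2w=\frac{(n-1)(n-3)}{w^3}+\frac{6(n-3)\e^2}{w^5}+\frac{15\e^4}{w^7}\ge0.\label{w:2}
\end{gather}

\begin{prop}\label{prop:key}
Uniformly in $\e$ and $T'$,
\[ \int_\R\iint\Big(\Delta w(y-y')\,G(s,y)-\frac14\Delta^2w(y-y')\,m(s,y)\Big)\rho(s,y')\,dy\,dy'\,ds\lesssim E^2. \]
\end{prop}

\begin{proof}
Below, $w$ and its derivatives are evaluated at $y-y'$, and a prime on a density means that it is evaluated at $(s,y')$ instead of $(s,y)$. Consider
\[ \mathcal M(s)=\iint\nabla w\cdot j\,\rho'\,dy\,dy'. \]
Both $\rho$ and $j$ belong to $W^{1,1}(\R_s,L^1_y)$ and have compact support. Thus $\mathcal M$ is absolutely continuous and vanishes for large $|s|$. By \eqref{fl:1}, \eqref{fl:2} and integration by parts in $y$ and $y'$,
\begin{align}
\frac{d\mathcal M}{ds}&=\iint\nabla^2w:\big(B\rho'-j\otimes j'\big)\,dy\,dy'\label{dM:1}\\
&\quad+\iint\Big(\Delta w\,G-\frac14\Delta^2w\,m\Big)\rho'\,dy\,dy'\label{dM:2}\\
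&\quad+\iint\Big(\Delta w\,r_2\rho'+\nabla w\cdot r_1\rho'+\nabla w\cdot j\,r_0'\Big)\,dy\,dy'.\label{dM:3}
\end{align}

The term \eqref{dM:1} is nonnegative. To see this, let
\[ \Xi=\psi_t(s,t',y')\nabla\psi(s,t,y)-\psi_t(s,t,y)\nabla\psi(s,t',y'). \]
Since $\nabla^2w$ is even, exchanging $y$ and $y'$ shows that the right hand side of \eqref{dM:1} equals
\[ \frac12\iint\nabla^2w:\big(B\rho'+B'\rho-2j\otimes j'\big)\,dy\,dy'=\frac12\iiiint\nabla^2w(\Xi,\Xi)\,dt\,dt'\,dy\,dy', \]
and $w$ is convex.

By \eqref{w:1} and the first bound in \eqref{bd:1}, the absolute value of \eqref{dM:3} is at most a constant times
\[ E\left(\sup_{y'}\int\frac{|r_2(s,y)|}{|y-y'|}\,dy+\int(|r_0|+|r_1|)\,dy\right). \]
Due to \eqref{bd:1} and \eqref{bd:2}, the integral in $s$ of this quantity is $O(E^2)$. Since $\int_\R\frac{d\mathcal M}{ds}\,ds=0$, the integral of \eqref{dM:2} is $O(E^2)$ as well.
\end{proof}

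\begin{proof}[Proof of Theorem \ref{th1}, part 1)]
Both terms in Proposition \ref{prop:key} are nonnegative, by \eqref{hyp}, \eqref{w:1} and \eqref{w:2}. We let $\e\to0$ and use Fatou's lemma. This gives \eqref{im:G} and, if $n\ge4$, \eqref{im:5}.

If $n=3$, then $-\Delta^2w=\e^{-3}K(\cdot/\e)$, where $K(y)=15(1+|y|^2)^{-7/2}$ is positive, radial, decreasing and integrable. Hence $(-\Delta^2w)*m\to(\int K)\,m$ almost everywhere, and we get \eqref{im:4}.
\end{proof}

By monotone convergence as $T'\to\infty$, we have in fact proved \eqref{im:4} and \eqref{im:5} for the extended solution, with
\begin{equation}\label{def:densR}
m=\int_\R\psi^2\,dt,\qquad\rho=\int_\R\psi_t^2\,dt.
\end{equation}
This is the form that we use next.

\subsection{The space-time bound}

Let $\alpha=\frac{d-4}4=\frac{n-3}4$. We denote by $\mathcal I_\alpha=(-\Delta_y)^{-\alpha/2}$ the Riesz potential on $\R^n$, with $\mathcal I_0$ the identity.

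\begin{proof}[Proof of Theorem \ref{th1}, part 2)]

\emph{Step 1: One null direction.}
Let $m$ and $\rho$ be given by \eqref{def:densR}. By \eqref{flux} and Hardy's inequality in $y$, they are finite almost everywhere. So $\psi(s,\cdot,y)\in H^1(\R)$ for almost every $(s,y)$. The embedding $\dot H^{1/4}(\R)\subset L^4(\R)$ and interpolation give
\[ \big\||D_t|^{1/4}\psi(s,\cdot,y)\big\|_{L^4_t}\lesssim\big\||D_t|^{1/2}\psi(s,\cdot,y)\big\|_{L^2_t}\le g(s,y),\qquad g:=(m\rho)^{1/4}. \]
Let $V=\mathcal I_\alpha|D_t|^{1/4}\psi$. The kernel of $\mathcal I_\alpha$ is nonnegative, so Minkowski's inequality yields $\|V(s,\cdot,y)\|_{L^4_t}\lesssim(\mathcal I_\alpha g)(s,y)$. We claim that
\begin{equation}\label{est:V}
\|V\|_{L^4_{s,t,y}}^4\lesssim E^2.
\end{equation}
If $d=4$, then $\alpha=0$ and this follows from \eqref{im:4}. If $d\ge5$, Lemma \ref{lem:riesz} gives, for fixed $s$,
\[ \|\mathcal I_\alpha g\|_{L^4_y}^4\lesssim\iint\frac{\sqrt{m\rho\,m'\rho'}}{|y-y'|^3}\,dy\,dy'\le\iint\frac{m\rho'}{|y-y'|^3}\,dy\,dy'. \]
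In the last inequality we used $2\sqrt{m\rho\,m'\rho'}\le m\rho'+m'\rho$ and the symmetry of the kernel. Now \eqref{est:V} follows from \eqref{im:5}.

\bigskip

\emph{Step 2: Combining $2d$ directions.}
Let $\zeta=(\tau,\xi)$ be the Fourier variable of $(t,x)$, and let $\xi^{(k)}\in\R^{d-1}$ be $\xi$ with its $k$-th coordinate removed. The change of variables $(s,t,y)\mapsto(t,x)$ preserves the measure, and it turns $\partial_t$ into $\partial_t+\partial_{x_1}$. We apply Step 1 with $\omega=\pm e_k$, noting that the extension of $u$ does not depend on $\omega$. We find that the functions $V_{k,\pm}$, obtained from $u$ by the multipliers
\[ |\xi^{(k)}|^{-\alpha}\,|\tau\pm\xi_k|^{1/4}, \]
satisfy $\|V_{k,\pm}\|_{L^4(\R^{1+d})}\lesssim E^{1/2}$.

One has $\max_{k,\pm}|\tau\pm\xi_k|=|\tau|+\max_k|\xi_k|\gtrsim|\zeta|$. So there is a smooth partition of unity $(\chi_{k,\pm})$ on $\R^{1+d}\setminus\{0\}$, homogeneous of degree $0$, such that $|\tau\pm\xi_k|\gtrsim|\zeta|$ on the support of $\chi_{k,\pm}$. Let
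\[ \mu_{k,\pm}(\zeta)=\chi_{k,\pm}(\zeta)\Big(\frac{|\zeta|}{|\tau\pm\xi_k|}\Big)^{1/4}\times\Big(\frac{|\xi|}{|\zeta|}\Big)^{1/4}\times\Big(\frac{|\xi^{(k)}|}{|\xi|}\Big)^{\alpha}. \]
Each of these three factors $\mu$ satisfies $|\zeta^\beta\partial^\beta\mu|\le C_\beta$ for all multi-indices $\beta$, away from the coordinate hyperplanes. By the Marcinkiewicz multiplier theorem \cite[Chapter IV]{Ste70}, $\mu_{k,\pm}(D)$ is bounded on $L^4$. As $\frac14-\alpha=\frac{5-d}4$, we have
\begin{equation}\label{eq:sum}
|\nabla_x|^{\frac{5-d}4}u=\sum_{k,\pm}\mu_{k,\pm}(D)V_{k,\pm},
\end{equation}
and \eqref{est:Z} follows.

Let us justify \eqref{eq:sum}. By Fubini's theorem, it holds when tested against Schwartz functions whose Fourier transform has compact support away from the subspaces $\{\xi^{(k)}=0\}$ and $\{\tau\pm\xi_k=0\}$. These test functions are dense in $L^{r}\cap L^{r'}$ for any two exponents $r,r'\in(1,\infty)$. The right hand side of \eqref{eq:sum} is in $L^4$. The Littlewood--Paley pieces (in $x$) of the left hand side are in $L^{\frac{2(d+1)}{d-1}}(\R^{1+d})$, by the Strichartz estimate for the two free waves in the extension. Hence both sides have the same Littlewood--Paley pieces, and they coincide.
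\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:leb}]
Let $\theta=4/a\in[0,1]$. Define $\sigma=1-\theta\frac{d-1}4$, which is nonnegative since $a\ge d-1$, and $\frac1r=\frac12-\frac\theta4$. Then $\frac dr-\sigma=\frac db$. By the Sobolev embedding and complex interpolation,
\[ \|u(t)\|_{L^b}\lesssim\||\nabla|^\sigma u(t)\|_{L^r}\lesssim\big\||\nabla|^{\frac{5-d}4}u(t)\big\|_{L^4}^\theta\|\nabla u(t)\|_{L^2}^{1-\theta}. \]
We take the $L^a$ norm in time and use \eqref{est:Z}.
\end{proof}

\section{Proof of Theorem \ref{th2}}\label{sec:3}

Let $p=\frac{d+2}{d-2}$ and $q_0=\frac{2(d+1)}{d-1}$, and let $q_0'$ be the exponent conjugate to $q_0$. For an interval $J$, we denote
\begin{gather*}
\|v\|_{S(J)}=\|v\|_{L^q(J\times\R^d)},\qquad\|v\|_{W(J)}=\||\nabla|^{1/2}v\|_{L^{q_0}(J\times\R^d)},\\
\|v\|_{Z(J)}=\big\||\nabla|^{\frac{5-d}4}v\big\|_{L^4(J\times\R^d)}.
\end{gather*}
In Theorem \ref{th2}, solutions are understood in the usual sense: $(u,\partial_tu)$ is continuous in $\dot H^1\times L^2$, and the $S$ and $W$ norms are finite on compact intervals. They are unique in this class (see \cite{GSV92,BCLPZ13}).

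We use two standard estimates. The first is the Strichartz inequality \cite{GV95}: for $t_0\in J$,
\begin{multline}\label{str}
\sup_{t\in J}\|\nabla_{t,x}v(t)\|_{L^2}+\|v\|_{S(J)}+\|v\|_{W(J)}\\
\lesssim\|\nabla_{t,x}v(t_0)\|_{L^2}+\big\||\nabla|^{1/2}(\partial_{tt}-\Delta)v\big\|_{L^{q_0'}(J\times\R^d)}.
\end{multline}
The second is the fractional chain rule \cite{CW91}: if $g\in\mathcal C^1(\R)$, $g(0)=0$ and $|g'(z)|\le3|z|^{p-1}$, then
\begin{equation}\label{chain}
\big\||\nabla|^{1/2}g(v)\big\|_{L^{q_0'}(J\times\R^d)}\lesssim\|v\|_{S(J)}^{p-1}\|v\|_{W(J)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
We may assume that $E>0$.

\bigskip

\emph{Step 1: Regular approximations.}
Let $\kappa=\frac{p-1}2\in(0,1]$ and, for $k\ge1$,
\[ f_k(z)=z\,g_k(z^2),\qquad g_k(r)=r\,(k^{-1}+r)^{\kappa-1}(1+r/k)^{-\kappa}. \]
Taking the logarithmic derivative, we see that $0\le rg_k'\le g_k\le\min(r,k)^\kappa$. Therefore $f_k$ is smooth and globally Lipschitz, it satisfies \eqref{hyp}, and
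\[ |f_k(z)|\le|z|^p,\qquad|f_k'(z)|\le3|z|^{p-1}. \]
Also, $f_k\to f$ locally uniformly.

Choose smooth compactly supported data that converge to $(u_0,u_1)$ in $\dot H^1\times L^2$, and let $u^k$ be the corresponding solution with nonlinearity $f_k$. It is global, because $f_k$ is Lipschitz. It is regular, because of finite speed of propagation and because $\nabla u^k$ solves a wave equation with a bounded potential. Its energy is at most $2E$ for large $k$. By the Sobolev embedding, its $S$ and $W$ norms are finite on compact intervals.

\bigskip

\emph{Step 2: The bound \eqref{est:S} for $u^k$.}
For $d=4$ and $d=5$, we have $q=5$ and $q=4$ respectively, and the bound is contained in Corollary \ref{cor:leb}.

Let $d\ge6$ and $\theta=\frac2{d-3}$. Then
\[ \theta\,\frac{5-d}4+\frac{1-\theta}2=0,\qquad\frac\theta4+\frac{1-\theta}{q_0}=\frac1q, \]
so that, by interpolation,
\begin{equation}\label{interp}
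\|v\|_{S(J)}\lesssim\|v\|_{Z(J)}^\theta\|v\|_{W(J)}^{1-\theta}.
\end{equation}
Let $\delta=cE^{-\frac{d-5}4}$, where $c>0$ is small and depends only on $d$. Observe that $\delta^\theta E^{\frac{1-\theta}2}=c^\theta$. By Theorem \ref{th1}, $\|u^k\|_{Z(\R)}^4\lesssim E^2$. Hence $\R$ is a union of $O(1+E^{d-3})$ intervals $J$ such that $\|u^k\|_{Z(J)}\le\delta$. On any compact subinterval $J'$ of such a $J$, \eqref{str}, \eqref{chain} and \eqref{interp} give
\[ \|u^k\|_{W(J')}\lesssim E^{1/2}+\big(\delta^\theta\|u^k\|_{W(J')}^{1-\theta}\big)^{p-1}\|u^k\|_{W(J')}. \]
If $c$ is small enough, a continuity argument yields $\|u^k\|_{W(J)}\lesssim E^{1/2}$. Then \eqref{interp} gives $\|u^k\|_{S(J)}\lesssim1$, and \eqref{str}, \eqref{chain} give $\|u^k\|_{S(J)}\lesssim E^{1/2}$. Summing over the intervals,
\[ \|u^k\|_{S(\R)}^q\lesssim(1+E^{d-3})\min(1,E^{q/2})\lesssim E^{q/2}+E^{d-3}. \]

\bigskip

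\emph{Step 3: Conclusion.}
By \eqref{str} and \eqref{chain}, there is $\eta_0>0$, depending only on $d$, such that
\begin{equation}\label{small}
\|u^k\|_{S(J)}\le\eta_0\quad\Longrightarrow\quad\|u^k\|_{W(J)}\lesssim E^{1/2}.
\end{equation}
In view of Step 2, $(u^k)$ is thus bounded in $S(\R)\cap W(\R)$. Moreover, $(\nabla_{t,x}u^k)$ is bounded in $L^\infty(\R,L^2)$. Along a subsequence, $u^k$ converges to some $u$, weakly in these spaces, in $\mathcal C_{loc}(\R,L^2_{loc})$ and almost everywhere. The sequence $f_k(u^k)$ is bounded in $L^\infty(\R,L^{\frac{2d}{d+2}})$ and converges almost everywhere to $f(u)$, hence also in the sense of distributions.

So $u$ solves \eqref{eq:nlw} on $\R$ and belongs to $S(\R)\cap W(\R)$. By \eqref{chain} and \eqref{str}, $(u,\partial_tu)$ is continuous in $\dot H^1\times L^2$. It is therefore the solution of the statement, and \eqref{est:S} follows from Fatou's lemma.

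Finally, for $\eta\le\eta_0$, we split $\R$ into at most $1+\eta^{-q}\|u\|_{S(\R)}^q$ intervals $J$ on which $\|u\|_{S(J)}\le\eta$. As in \eqref{small}, $\|u\|_{W(J)}\lesssim E^{1/2}$. Let $v_J$ be the free wave that has the same Cauchy data as $u$ at some point of $J$. Applying \eqref{str} to $u-v_J$, and then \eqref{chain}, we get \eqref{est:free}.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{sec:4}

We follow the iteration scheme of \cite{Tao07}, with Corollary \ref{cor:leb} in place of the radial Morawetz estimate. The function $f$ is smooth, and it satisfies \eqref{hyp} because $f(z)/z$ is nonnegative and increases with $|z|$. Also,
\begin{equation}\label{f:der}
|f^{(i)}(z)|\lesssim|z|^{3-i}\sqrt{\log(2+z^2)}\qquad\text{for }i=0,1,2.
\end{equation}
By time reversal, it suffices to consider $t\ge0$. The classical local theory provides a smooth regular solution on a maximal interval $[0,T^*)$, which is unbounded if $T^*<\infty$. For $J\subset[0,T^*)$, let
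\begin{gather*}
A(J)=\int_J\|u(t)\|_{L^{16/3}}^4\,dt,\qquad Y(t)=\sum_{|\beta|\le2}\|\nabla_{t,x}\partial_x^\beta u(t)\|_{L^2},\\
X(J)=\sum_{|\beta|\le2}\Big(\|\nabla_{t,x}\partial_x^\beta u\|_{L^\infty(J,L^2)}+\|\partial_x^\beta u\|_{L^2(J,L^8)}\Big).
\end{gather*}
Corollary \ref{cor:leb} gives
\begin{equation}\label{A}
A([0,T^*))\lesssim E^2.
\end{equation}

\begin{lem}\label{lem:step}
There are absolute constants $C_0\ge1$ and $c_0>0$ with the following property. If $J\subset[0,T^*)$ is an interval with left endpoint $t_0$, if $M\ge\max(2,Y(t_0))$ and if
\[ A(J)\le\frac{c_0}{\log(2C_0M)}, \]
then $X(J)\le2C_0M$.
\end{lem}

\begin{proof}
We may assume that $J$ is compact. The Sobolev embedding gives $\|u\|_{L^\infty(J\times\R^4)}\lesssim X(J)$. Let $\ell=\sqrt{\log(2+X(J))}$. By \eqref{f:der}, for $|\beta|\le2$,
\[ |\partial_x^\beta f(u)|\lesssim\ell\,\big(u^2|\partial_x^\beta u|+|u||\nabla u|^2\big). \]
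H\"older's inequality and the Gagliardo--Nirenberg inequality $\|\nabla u\|_{L^{32/5}}^2\lesssim\|u\|_{L^{16/3}}\|\nabla^2u\|_{L^8}$ then give
\[ \|\partial_x^\beta f(u)\|_{L^2}\lesssim\ell\,\|u\|_{L^{16/3}}^2\big(\|\partial_x^\beta u\|_{L^8}+\|\nabla^2u\|_{L^8}\big). \]
Integrating in time, we get
\begin{equation}\label{nl}
\|\partial_x^\beta f(u)\|_{L^1(J,L^2)}\lesssim\ell\,A(J)^{1/2}X(J).
\end{equation}
In dimension $4$, the Strichartz estimates \cite{KT98} bound $\|\nabla_{t,x}v\|_{L^\infty L^2}+\|v\|_{L^2L^8}$ by a constant times $\|\nabla_{t,x}v(t_0)\|_{L^2}+\|(\partial_{tt}-\Delta)v\|_{L^1L^2}$. Hence, for some $C_0\ge1$,
\[ X(J)\le C_0M+C_0\sqrt{\log(2+X(J))}\,A(J)^{1/2}X(J). \]
If $X(J)\le2C_0M$ and $c_0$ is small enough, this improves to $X(J)\le\frac32C_0M$. As $X([t_0,t])$ is continuous in $t$ and equals $Y(t_0)$ at $t=t_0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
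Let $M_k=(2C_0)^k(2+Y(0))$ and $t_0=0$. As long as it is possible, define $t_{k+1}\in(t_k,T^*)$ by
\[ A([t_k,t_{k+1}])=\frac{c_0}{\log M_{k+1}}. \]
By Lemma \ref{lem:step} and induction, $X([t_k,t_{k+1}])\le M_{k+1}$, and in particular $Y(t_{k+1})\le M_{k+1}$. If $t_K$ is defined, then \eqref{A} implies
\[ E^2\gtrsim\sum_{k=1}^K\frac1{\log M_k}\gtrsim\sum_{k=1}^K\frac1{k+\log M_0}\gtrsim\log\Big(1+\frac K{\log M_0}\Big). \]
So the construction stops at some $K\le e^{CE^2}\log M_0$. For this $K$, we have $A([t_K,T^*))\le c_0/\log M_{K+1}$, and Lemma \ref{lem:step} gives $X([t_K,T^*))\le M_{K+1}$.

Thus $Y$, and with it $\|u\|_{L^\infty}$, is bounded on $[0,T^*)$. Hence $T^*=+\infty$, and the bound $Y\le M_{K+1}$ yields \eqref{est:H3}. Finally, \eqref{nl} shows that $f(u)\in L^1([0,+\infty),L^2)$, so that $u$ scatters in $\dot H^1\times L^2$.
\end{proof}

\appendix

\section{Computations on the weight and on Riesz potentials}\label{app}

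Let $w=(\e^2+|y|^2)^{1/2}$ on $\R^n$. Then
\[ \nabla w=\frac yw,\qquad\nabla^2w=\frac1w\Big(\mathrm{Id}-\frac{y\otimes y}{w^2}\Big)\ge0, \]
and for any real $\gamma$,
\[ \Delta w^\gamma=\gamma(\gamma+n-2)w^{\gamma-2}-\gamma(\gamma-2)\e^2w^{\gamma-4}. \]
For $\gamma=1$, this reads $\Delta w=(n-1)w^{-1}+\e^2w^{-3}$, which gives \eqref{w:1}. For $\gamma=-1$ and $\gamma=-3$, we find
\[ -\Delta w^{-1}=(n-3)w^{-3}+3\e^2w^{-5},\qquad-\Delta w^{-3}=3(n-5)w^{-5}+15\e^2w^{-7}, \]
and \eqref{w:2} follows.

\bigskip

The next lemma is the inequality used for the Schr\"odinger equation in \cite{Vis07,TVZ07}. We include its proof for completeness.

\begin{lem}\label{lem:riesz}
Let $n\ge4$ and $\alpha=\frac{n-3}4$. For every measurable $g\ge0$ on $\R^n$,
\[ \|\mathcal I_\alpha g\|_{L^4}^4\lesssim\iint\frac{g(y)^2g(y')^2}{|y-y'|^3}\,dy\,dy'. \]
\end{lem}

\begin{proof}
By monotone convergence, we may assume that $g$ is bounded and has compact support. For $N\in2^{\mathbb Z}$, the Littlewood--Paley piece of $\mathcal I_\alpha g$ at frequency $N$ is $N^{-\alpha}K_N*g$, where $K_N=N^nK(N\cdot)$ and $K$ is a fixed Schwartz function. The Cauchy--Schwarz inequality gives $|K_N*g|^2\lesssim|K_N|*g^2$. Since $0<2\alpha<n$, we also have $\sum_NN^{-2\alpha}|K_N(y)|\lesssim|y|^{2\alpha-n}$. Therefore
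\[ \sum_N|N^{-\alpha}K_N*g|^2\lesssim\mathcal I_{2\alpha}(g^2). \]
By the Littlewood--Paley inequality,
\[ \|\mathcal I_\alpha g\|_{L^4}^4\lesssim\|\mathcal I_{2\alpha}(g^2)\|_{L^2}^2=\int g^2\,\mathcal I_{4\alpha}(g^2)\,dy, \]
and the kernel of $\mathcal I_{4\alpha}=\mathcal I_{n-3}$ is a multiple of $|y|^{-3}$.
\end{proof}

\end{document}
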